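\documentclass[12pt,a4paper]{article}
\usepackage{a4wide,amsmath,amssymb,amsthm}

\newcommand\Z{{\mathbb Z}}
\newcommand\F{{\mathbb F}}
\newcommand\E{{\mathbb E}}
\newcommand\ol{\overline}
\newcommand\td{\tilde}
\newcommand\eps{\varepsilon}
\newcommand\la{\langle}
\newcommand\ra{\rangle}
\newcommand\supp{\operatorname{supp}}
\newcommand\tl{\operatorname{tl}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\begin{document}

\title{Computing intersection numbers of closed curves\\ via homology of $p$-coverings of polynomial degree}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Boggi and Zalesskii proved that the homology of the $p$-coverings of a hyperbolic surface detects
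whether two closed curves can be made disjoint. We show that it determines their geometric
intersection number, and we find how large a covering is needed. A system of curves in minimal
position with $N$ double points has a $p$-covering of degree at most $N^{C_p}$ in which every
elevation is simple and any two elevations meet at most once. The intersection number can already be
read off from a tower of $C\log N$ cyclic coverings of degree $p$. The constant $C$ depends neither on
the surface nor on $p$, and the order $\log N$ is optimal for every $p$.

As applications, we prove a conjecture of Gamburd, Hoory, Shahshahani, Shalev and Vir\'ag on random
towers of double coverings, and we bound the depth of a curve in the lower central series by a
polynomial in its self-intersection number, independently of the genus.
\end{abstract}

\section{Introduction}
Hempel \cite{Hempel} proved that surface groups are residually finite by removing the double points of
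a curve, one after another, in a tower of coverings. Scott \cite{Scott} then showed that every
non-power closed curve has a simple lift to some finite covering. Boggi and Zalesskii found that the
crossings which survive in coverings become visible in homology. The essential case of their main
result (Theorem~2.3 in \cite{BZ}) is the following:
\begin{itemize}
\item[$\star$]{\it Fix a prime $p$. Two closed curves on an oriented hyperbolic surface of finite type
have geometric intersection number zero if and only if, in every $p$-covering, each elevation of the
first has algebraic intersection number zero with each elevation of the second.}
\end{itemize}
Their proof is a compactness argument in the $p$-adic solenoid. It does not say how large a covering
has to be examined.

Several related results are known. Wang and Xu \cite{WX} use the analogue of $\star$ for all finite
coverings to prove that simple closed curves are profinitely rigid. They observe (Remark~6.3 there) that
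any given crossing is the image of the only common point of two elevations to some finite covering.
For two simple curves, Greene \cite{Greene} bounds the degree of a covering with two lifts meeting
once by an unspecified function of the intersection number. For a single curve, one simple lift can be
found in degree linear in the number of double points \cite{AGPS,AN}. None of these results controls the
monodromy group. The closest quantitative work on $p$-coverings is by Malestein and Putman \cite{MP2}.
Given two non-isotopic \emph{simple} curves with $N$ crossings, they use random double coverings to build
a tower of height $O(\log N)$ to which exactly one of the two curves lifts.

In Section~\ref{statements}, we state an effective form of $\star$ for arbitrary curves. It gives the
exact intersection number, its constants do not depend on the surface, and the height of the tower has
the optimal order of magnitude.

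In Section~\ref{paths}, we prove the main technical result: for a reduced word of length $n$, there is
a $p$-covering of height $O(\log n)$ of the bouquet of circles in which \emph{all} lifts of the word are
embedded paths. As in \cite{GHSSV} and \cite{MP2}, the tower is chosen at random. The new ingredients are
a weight on the loops of a path which accounts for null-homologous loops, and a biased choice of the
covering which treats all sheets at once.

In Section~\ref{cosets}, we deduce an effective version, for free groups, of the separability of double
cosets of cyclic subgroups (Theorem~A.2 in \cite{BZ}). In Section~\ref{surfaces}, we transfer it to
surfaces and prove the main theorem. This uses a quantitative form of Baumslag's twisting argument
\cite{Baumslag}, given in the appendix. Section~\ref{applications} contains the lower bounds and the
application to the lower central series.

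\section{Intersection numbers and $p$-coverings}\label{statements}
Let $S$ be a connected oriented surface of finite type with $\chi(S)<0$, and let $\Pi$ be its fundamental
group. For a subgroup $K$ of finite index, let $S_K\to S$ be the associated covering and
$\la\_,\_\ra_K$ the intersection pairing on $H_1(\ol{S}_K,\Z)$, where $\ol{S}_K$ is obtained by filling in
the punctures. The \emph{elevations} of a closed curve are the components of its pull-back to $S_K$. A curve is
\emph{non-power} if it represents a non-trivial element of $\Pi$ which is not a proper power.

We call $S_K\to S$ a \emph{$p$-covering} if its monodromy group is a $p$-group. It need not be normal.
Equivalently, it is a tower of $k$ normal coverings of degree $p$, for some $k$ which we call its
\emph{height}. Put $\Pi_{[0]}=\Pi$ and $\Pi_{[k+1]}=[\Pi_{[k]},\Pi_{[k]}]\,\Pi_{[k]}^p$. Then $\Pi_{[k]}\leq K$
whenever $S_K$ is a $p$-covering of height at most $k$. Logarithms are in base $2$ unless otherwise indicated.

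\begin{definition}
A \emph{taut system} on $S$ is a finite family $\Gamma$ of non-power closed curves, whose only
singularities are transverse double points, and whose lifts to the universal covering are embedded lines
any two of which meet at most once. A double point of the pull-back of $\Gamma$ to a covering is
\emph{solitary} if the two elevations which cross there are distinct and have no other common point.
\end{definition}

Any finite family of non-power curves, repetitions allowed, is homotopic to a taut system: take geodesics
and small horocycles and perturb them. A taut system realizes the geometric intersection numbers
$|\alpha\cap\beta|_G$ (cf.\ \cite{FHS}). Our main result is the following.

\begin{theorem}\label{main}
There are an absolute constant $C$ and, for every prime $p$, a constant $C_p$ with the following
property. Let $\Gamma$ be a taut system on $S$ with at most $N$ double points, where $N\geq2$.
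\begin{enumerate}
\item[(i)] There is a $p$-covering of degree at most $N^{C_p}$ in which all double points are solitary.
That is, all elevations are simple and any two of them meet at most once.
\item[(ii)] There is a $p$-covering of height at most $C\log N$ in which the number of non-solitary double
points is at most $1/N$ times the degree.
\end{enumerate}
\end{theorem}

For closed curves $\alpha$ and $\beta$, let us define
$$I_K(\alpha,\beta):=\frac{1}{[\Pi:K]}\sum_{\td\alpha,\td\beta}\big|\la\td\alpha,\td\beta\ra_K\big|,$$
where $\td\alpha$ and $\td\beta$ run over their elevations to $S_K$. This number only depends on the homology
classes of the elevations. Clearly $I_K(\alpha,\beta)\leq|\alpha\cap\beta|_G$. Let us also put
$$N(\alpha,\beta):=2+|\alpha\cap\alpha|_G+|\alpha\cap\beta|_G+|\beta\cap\beta|_G,$$
where $|\alpha\cap\alpha|_G$ is twice the minimal number of double points of the non-power curve $\alpha$.

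\begin{corollary}\label{formula}
Let $\alpha,\beta$ be non-power closed curves, not necessarily distinct, let $N=N(\alpha,\beta)$ and let $p$ be a prime.
\begin{enumerate}
\item[(i)] $|\alpha\cap\beta|_G=I_K(\alpha,\beta)$ for some $p$-covering $S_K$ of degree at most $N^{C_p}$.
\item[(ii)] $|\alpha\cap\beta|_G=\lceil I_K(\alpha,\beta)\rceil$ for some $p$-covering $S_K$ of height at most $C\log N$.
\item[(iii)] $|\alpha\cap\beta|_G=I_K(\alpha,\beta)$ for every subgroup $K$ of finite index in $\Pi_{[k]}$, if $k\geq C\log N$.
\end{enumerate}
\end{corollary}

\begin{proof}
Represent $\alpha$ and $\beta$ by a taut system of two curves. It has at most $N$ double points. A solitary
point at which an elevation of $\alpha$ crosses one of $\beta$ contributes $1$ to the sum defining $I_K$. This gives (i) and (ii).

Let $S_L$ be the covering of Theorem~\ref{main}(ii). It has a solitary point above every double point of the
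system. Suppose that two elevations to the normal covering associated to $\Pi_{[k]}\leq L$ cross. After a deck
transformation, one of their crossings lies above a solitary point of $S_L$. Then all their crossings lie above
that point, and so they have the same sign. This property passes to all further coverings, which proves (iii).
\end{proof}

The number $I_K(\alpha,\beta)$ vanishes exactly when the submodules of $H_1(\ol S_K,\Z)$ spanned by the elevations of
$\alpha$ and of $\beta$ are orthogonal. Moreover, $I_K(\alpha^r,\beta)=rI_K(\alpha,\beta)$ for $r\geq1$. So (iii) contains
Theorem~2.3 of \cite{BZ}, for every class of finite groups considered there. The bounds are optimal in the following sense.

\begin{proposition}\label{sharp}
Let $S$ be closed of genus $2$ and let $k\geq2$.
\begin{enumerate}
\item[(i)] There are non-power curves with $|\alpha\cap\beta|_G=2$ and $N(\alpha,\beta)\leq4\cdot16^k$ such that, for every
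prime $p$, we have $I_K(\alpha,\beta)=0$ for all $p$-coverings of height at most $k$, for all normal $p$-coverings
of height at most $2^k$, and for $K=\Pi_{[k]}$.
\item[(ii)] For every prime $p$, there are non-power curves with $|\alpha\cap\beta|_G=2$ and $N(\alpha,\beta)\leq4p^k+2$ such that
$I_K(\alpha,\beta)=0$ for all $p$-coverings of degree at most $p^k$.
\end{enumerate}
\end{proposition}

Thus the order $\log N$ in parts (ii) and (iii) of Corollary~\ref{formula} cannot be lowered for any $p$, even if one only
wants to detect that the curves intersect. Also $C_p\geq\max(1,\frac14\log p)$, and no polynomial bound holds for
normal $p$-coverings. We do not determine the best exponent. In particular, we do not know whether $C_p=O(\log p)$
is possible in Theorem~\ref{main}(i), or whether linear degree suffices for $p=2$.

From now on, the constants implied by $O(\cdot)$ are absolute, and those implied by $O_p(\cdot)$ depend only on $p$.

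\section{Lifting paths to $p$-coverings of graphs}\label{paths}
A \emph{$p$-set} of a group is a non-empty finite set $\Omega$ with a right action which factors through a finite
$p$-group. Its \emph{height} is $\log_p|\Omega|$. Products, orbits and pull-backs of $p$-sets are $p$-sets. The orbits of
any subgroup have $p$-power cardinality. Hence, if $d$ is the largest power of $p$ with $d\leq|\Omega|$, all $d$-th
powers act trivially. We call $d$ the \emph{period} of $\Omega$.

Let $F$ be a free group with a fixed finite basis and word length $|\cdot|$. We regard a $p$-set $\Omega$ of $F$ as a
graph covering the bouquet of circles, with an edge from $o$ to $ox$ for each basis element $x$. A word $w$ has a lift
starting at each $o\in\Omega$, whose cellular $1$-chain we denote by $[w]_o$. A $1$-cochain $f$ on $\Omega$ with values in a
finite abelian $p$-group $V$ defines a new $p$-set, which covers $\Omega$:
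$$\Omega_f:=\Omega\times V,\qquad(o,v)w:=(ow,\,v+f([w]_o)).$$

\begin{theorem}\label{embed}
Let $p$ be a prime and $W$ a set of reduced words of total length at most $n$, where $n\geq2$. There is a $p$-set of
height $O(\log n)$ in which no lift of a word of $W$ visits a vertex twice. In particular, the non-trivial elements
of $W$ act without fixed points.
\end{theorem}

Let $P\colon[0,l]\to\Omega$ be a reduced edge path. Subintervals of $[0,l]$ will have integer endpoints, and those of
length $1$ are called \emph{steps}. We write $|I|$ for the length of $I$, and $\rho(I,J)$ for the length of the smallest
interval containing $I$ and $J$. A \emph{return} of $P$ is an interval $[s,t]$ such that $s<t$ are consecutive visits
of $P$ to the same vertex. A return is determined by either of its endpoints.

Fix an integer $A\geq2$ and put $\eps:=300\,(3/4)^A$. For a step $x$, let us define
$$\omega(I,x):=|I|^{-A}\rho(I,x)^{-2},\qquad U_x(P):=\sum_{I\text{ return of }P}\omega(I,x).$$
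A return $I$ is \emph{crowded} if
$$\sum_{|J|\leq3|I|/4}\frac{|I|^2}{|J|\,\rho(I,J)^2}>\frac18,$$
where $J$ runs over returns of $P$. Otherwise it is \emph{clear}. We will often use the inequality
\begin{equation}\label{seven}
\sum_{j\in\Z}\max(r,|j|)^{-2}\leq 7/r\qquad(r\geq1).
\end{equation}

\begin{lemma}\label{clear}
Let $I$ be a clear return of $P$, of length $\ell$.
\begin{enumerate}
\item[(i)] At least $\ell/4$ edges are traversed exactly once by $P|_I$.
\item[(ii)] For an edge $e$, put $\tau_{P,I}(e):=\sum_x\ell^2\rho(I,x)^{-2}$, summed over all steps $x$ at which $P$ traverses
$e$ in either direction. Then $\sum_e\tau_{P,I}(e)^2\leq280\,\ell$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $s$ be the left endpoint of $I$.

(i) If this fails, the graph $P(I)$ has fewer than $5\ell/8$ edges. It is connected and is not a tree, so it has fewer than
$5\ell/8$ vertices. Hence $I$ contains more than $3\ell/8+1$ returns. Those longer than $3\ell/4$ start in $[s,s+\ell/4)$, so
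there are fewer than $\ell/4+1$ of them. The others, more than $\ell/8$ in number, each contribute at least $1/\ell$ to the sum
above. So $I$ is crowded, a contradiction.

(ii) For a step $x=[j-1,j]$, put $\kappa(x):=\ell^2\rho(I,x)^{-2}$. Let $J_x$ be the return starting at $j$ and put
$\delta(x):=\min(|J_x|,\ell)$, with $\delta(x):=\ell$ if there is no such return. Suppose that a later step $[j'-1,j']$
traverses the same edge. Then either $P(j')=P(j)$, or $P(j'-1)=P(j)$ and $j'-1>j$, since $P$ is reduced. In both cases
$\delta(x)\leq j'-j$. So the sets $\{j,\dots,j+\delta(x)-1\}$ attached to the steps $x$ over a given edge $e$ are disjoint.
For $i$ in such a set, we have $\max(\ell,|i-s|)\leq2\rho(I,x)$. By \eqref{seven}, it follows that
$\sum_{x\text{ over }e}\delta(x)\kappa(x)\leq28\ell$. The Cauchy--Schwarz inequality now gives
$$\sum_e\tau_{P,I}(e)^2\leq28\ell\sum_x\kappa(x)/\delta(x).$$
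By \eqref{seven}, $\sum_x\kappa(x)\leq7\ell$, so the steps with $\delta(x)>3\ell/4$ contribute at most $28/3$ to the last sum.
For the other steps, $\delta(x)=|J_x|$ and $\rho(I,J_x)\leq2\rho(I,x)$. Since $I$ is clear, they contribute at most $4/8$.
The sum is thus less than $10$.
\end{proof}

By (i), a clear return has non-zero homology class modulo $p$. The next lemma shows that all other returns are negligible.

\begin{lemma}\label{lift}
Let $P'$ be a lift of $P$ to a covering graph and let $x$ be a step. Then
$$U_x(P')\leq\sum_I\omega(I,x)+\eps\,U_x(P),$$
where $I$ runs over the clear returns of $P$ on which $P'$ is closed.
\end{lemma}

\begin{proof}
A return $I'$ of $P'$ which is not a return of $P$ is a union of at least two consecutive returns of $P$. The first or the
last of these, say $J$, has $|J|\leq|I'|/2$, and then $\omega(I',x)\leq2^{-A}\omega(J,x)$. Each $J$ arises at most twice in
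this way. So these returns contribute at most $2^{1-A}U_x(P)$.

It remains to bound the total weight of the crowded returns of $P$. By their definition,
$$\sum_{I\text{ crowded}}\omega(I,x)\leq8\sum_J\frac1{|J|}\sum_{|I|\geq4|J|/3}\frac{|I|^{2-A}}{\rho(I,x)^2\rho(I,J)^2}.$$
From $\rho(J,x)\leq\rho(I,x)+\rho(I,J)$, we get
$$\rho(I,x)^{-2}\rho(I,J)^{-2}\leq2\rho(J,x)^{-2}\big(\rho(I,x)^{-2}+\rho(I,J)^{-2}\big).$$
Put $r=4|J|/3$. Returns have distinct left endpoints, so \eqref{seven} gives $\sum_{|I|\geq r}\rho(I,T)^{-2}\leq7/r$ for every
interval $T$. The inner sum above is therefore at most $28\,r^{1-A}\rho(J,x)^{-2}$. The crowded returns thus have total weight
at most $224\,(3/4)^{A-1}U_x(P)$. Finally, $224\,(3/4)^{A-1}+2^{1-A}\leq\eps$.
\end{proof}

Let us now put $q:=p^{27}$ and take the least $A$ with $\eps\leq1/q$, so that $A=O(\log q)$. For a $p$-set $\Omega$ and an edge $e$
of $\Omega$, let
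$$D_e:=\sum_{(P,x)}U_x(P),\qquad Z(\Omega):=\sum_eD_e^2,$$
where $P$ runs over all lifts to $\Omega$ of the words of $W$, and $x$ over the steps at which $P$ traverses $e$.

\begin{lemma}\label{step}
There is a cochain $f$ on $\Omega$, with values in $V=\F_p^{27}$, such that $Z(\Omega_f)\leq q^{-1/2}Z(\Omega)$.
\end{lemma}

\begin{proof}
Write $Z=Z(\Omega)$. For a clear return $I$ of a lift $P$, the chain of $P|_I$ spans a line $c$ in $C_1(\Omega,\F_p)$. Let $R_c$ be the
set of all pairs $(P,I)$ which give the line $c$. We only consider lines with $R_c\neq\emptyset$, and we put
$$\mu_c:=\sum_{(P,I)\in R_c}|I|^{-A-2},\qquad G_c(e):=\sum_{(P,I)\in R_c}|I|^{-A-2}\,\tau_{P,I}(e).$$
Then $\sum_cG_c(e)\leq D_e$. If $e\in\supp c$, then $\tau_{P,I}(e)\geq1$ for all $(P,I)\in R_c$. Hence
\begin{equation}\label{load}
\sum_{c:\,e\in\supp c}\mu_c\leq D_e.
\end{equation}
By Lemma~\ref{clear}(i), $|I|\leq4|\supp c|$ for $(P,I)\in R_c$. So Lemma~\ref{clear}(ii) and convexity give
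\begin{equation}\label{diag}
\sum_eG_c(e)^2\leq1120\,|\supp c|\,\mu_c^2.
\end{equation}

Order the edges so that $D_e$ is non-increasing, and let $e(c)$ be the last edge of $\supp c$. Call $c$ \emph{heavy} if
$\mu_c\geq2D_{e(c)}/q$, and \emph{light} otherwise. By \eqref{load}, each edge is the last edge of at most $q/2$ heavy lines.
A light line satisfies $\mu_c<2D_e/q$ for all $e\in\supp c$. Using \eqref{load} again, we get
\begin{equation}\label{light}
\sum_{c\text{ light}}|\supp c|\,\mu_c^2=\sum_e\ \sum_{c\text{ light}:\,e\in\supp c}\mu_c^2\leq\frac2q\,Z.
\end{equation}

We choose the values of $f$ one edge at a time, in the given order. The value $f(e)$ is taken uniformly at random among
those for which $f(c)\neq0$ for every heavy $c$ with $e(c)=e$. Each such $c$ excludes one value, so at least $q/2$ values are
available. Thus $f$ vanishes on no heavy line, and it vanishes on a given light line with probability at most $2/q$. The span of
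two distinct lines has a basis whose two vectors have different last edges. So $f$ vanishes on both lines with probability at
most $4/q^2$. Put $H_e:=\sum_{c:\,f(c)=0}G_c(e)$. By \eqref{diag} and \eqref{light},
$$\E\sum_eH_e^2\leq\frac4{q^2}Z+\frac2q\cdot1120\cdot\frac2qZ=\frac{4484}{q^2}Z.$$

Let $e'$ be one of the $q$ edges of $\Omega_f$ above $e$. For each pair $(P,x)$ in the sum defining $D_e$, exactly one lift of $P$
traverses $e'$ at the step $x$. By Lemma~\ref{lift}, $D_{e'}\leq H_e+\eps D_e$. Therefore
$$\E\,Z(\Omega_f)\leq2q\Big(\frac{4484}{q^2}+\eps^2\Big)Z\leq\frac{8970}{q}Z\leq q^{-1/2}Z,$$
because $q\geq2^{27}>8970^2$. Some choice of $f$ does at least as well as the mean.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{embed}]
For the one-point $p$-set, $Z\leq(\sum_eD_e)^2\leq n^4$. On the other hand, $Z(\Omega)\geq n^{-2A-4}$ as soon as some lift to $\Omega$
has a return. So no return is left after $k$ applications of Lemma~\ref{step}, if $k>(4A+16)\log n/\log q$. Since $A=O(\log q)$, we can
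take $k=O(\log n)$. The resulting $p$-set has height $27k$.
\end{proof}

\begin{remark}
Let $W_k(p)$ be the $k$-fold iterated wreath product of $\Z/p$. By Theorem~\ref{embed}, its shortest law has length at least $2^{ck}$,
for an absolute constant $c>0$. The lower bounds in \cite{GHSSV} and in Proposition~6.4 of \cite{Bradford} are linear in $k$.

Sending the basis of $F$ to independent uniform elements of $W_k(p)$ amounts to choosing a uniform $\F_p$-valued cochain at each of $k$
successive floors. Take $A=25$, so that $\eps<1/4$. By Lemmas~\ref{clear}(i) and \ref{lift}, each floor multiplies the expectation of
$U_x$ by at most $1/p+\eps\leq3/4$. Hence a given lift of a reduced word of length $n$ visits some vertex twice with probability at most
$n^{28}(3/4)^k$. For $p=2$, this proves the conjecture in \S5 of \cite{GHSSV} that, for $k=O(\log n)$, with probability at least $1/2$
some lift has no repeated edge (a ``free amoeba'', in their terminology).
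\end{remark}

\section{Double cosets in free groups}\label{cosets}

\begin{definition}
A triple $(a,h,b)$ of elements of a free group or of a surface group is \emph{admissible} if $a$ and $b$ are non-powers which do not commute,
and either $h=1$ or $h\notin\la a\ra\la b\ra$. A point $o$ of a $p$-set \emph{resolves} the triple if, for all $s,t\in\Z$,
$$oa^shb^t=o\quad\Longrightarrow\quad h=1\ \text{ and }\ oa^s=o.$$
\end{definition}

\begin{theorem}\label{double}
Let $n\geq2$, and consider at most $n$ admissible triples in $F$, with entries of length at most $n$.
\begin{enumerate}
\item[(i)] There is a $p$-set of cardinality $n^{O_p(1)}$ in which every point resolves all the triples.
\item[(ii)] There is a $p$-set of height $O(\log n)$ in which a proportion at least $1-1/n$ of the points resolve all the triples.
\end{enumerate}
\end{theorem}

This does not follow directly from Theorem~\ref{embed}, because the range of the exponents $s$ and $t$ grows with the $p$-set. We will
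show instead that the closed paths to be avoided are non-zero in homology. They can then be opened by an elementary abelian covering,
which multiplies the orders of $a$ and $b$ by at most $p$.

\begin{lemma}\label{abelian}
Consider a $p$-set $\Omega$ and at most $n$ triples $(a,h,b)$ of elements of $F$. There is a cochain $f$, with values in an elementary
abelian group of order at most $np^3|\Omega|^3$, such that $a^shb^t$ can fix a point $(o,v)$ of $\Omega_f$ only if $[a^shb^t]_o\equiv0\bmod p$.
\end{lemma}

\begin{proof}
If $d$ is the period of $\Omega$, these chains modulo $p$ depend only on $s,t\bmod pd$. So there are at most $np^2|\Omega|^3$ of them. Let
$|V|$ be the least power of $p$ exceeding this number. A uniform $V$-valued cochain vanishes on a given non-zero chain with probability $1/|V|$.
Hence some cochain vanishes on none of the non-zero ones.
\end{proof}

Let $T$ be the Cayley tree of $F$. For each $a\neq1$, fix an edge $\eps_a$ of the segment $[1,a]$ which lies on the axis of $a$. For $c\in F$, put
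$$G(a,c):=\{g\in F\mid g^{-1}\eps_a\subset[1,c]\}.$$
This set has at most $|c|$ elements, each of length at most $|a|+|c|$, and $G(a,a)\cap\la a\ra=\{1\}$. Given a point $o$ of a $p$-set $\Omega$, put
$d:=|o\la a\ra|$ and let $e_i$ be the image of $a^i\eps_a$ under the covering $T\to\Omega$, $w\mapsto ow$. Then $e_i=e_j$ if and only if $i\equiv j\bmod d$, and:
\begin{equation}\label{traverse}
\text{the lift of $c$ at $o'$ traverses $e_i$ once for each $g\in G(a,c)$ with $oa^ig=o'$.}
\end{equation}
Let us say that $i\in\Z$ is \emph{exposed} if $oa^ig\notin o\la a\ra$ for all $g\in G(a,a)\smallsetminus\{1\}$.

\begin{lemma}\label{window}
Let $M\leq d$, and let $i\in[0,M)$ and $i'\in[-M,0)$ be exposed. If the coefficients of $e_i$ and $e_{i'}$ in $[a^s]_o$ are divisible by $p$,
then $s\equiv s_0\bmod pd$ for some $s_0$ with $|s_0|<M$.
\end{lemma}

\begin{proof}
Write $s=md+s'$ with $0\leq s'<d$. By \eqref{traverse}, the coefficient of $e_i$ is, up to sign, $m+1$ if $i<s'$ and $m$ otherwise. That of
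$e_{i'}$ is, up to sign, $m+1$ if $d+i'<s'$ and $m$ otherwise. If $s'\leq i$, then $p\mid m$ and we take $s_0=s'$. If $s'>i$, then $p\mid m+1$.
This forces $d+i'<s'$, and we take $s_0=s'-d$.
\end{proof}

We first treat single cyclic subgroups. By a \emph{pair} $(g,a)$ we mean a non-power $a$ together with an element $g\notin\la a\ra$. Then $g$ commutes
with no non-trivial power of $a$. A point $o$ \emph{separates} the pair if $og\notin o\la a\ra$. In that case, so does every point above $o$ in a
covering $p$-set. Our convention for commutators is $[u,v]=uvu^{-1}v^{-1}$.

\begin{lemma}\label{cyclic}
Let $n\geq2$, and consider at most $n$ pairs with entries of length at most $n$.
\begin{enumerate}
\item[(i)] There is a $p$-set of cardinality $n^{O_p(1)}$ in which every point separates all the pairs.
\item[(ii)] There is a $p$-set of height $O(\log n)$ in which a proportion at least $1-1/n$ of the points separate all the pairs.
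\end{enumerate}
\end{lemma}

\begin{proof}
(ii) Put $M:=2n^2$. By Theorem~\ref{embed}, there is a $p$-set $\Omega$ of height $O(\log n)$ on which $[a^j,g]$ has no fixed point, for all pairs
and all $0<j<M$. Fix a pair and let $E_t:=\{o\mid og=oa^t\}$. If $o$ and $oa^j$ both lie in $E_t$, then $[a^j,g]$ fixes $o$. So the sets $E_ta^j$,
for $0\leq j<M$, are disjoint, and $|E_t|\leq|\Omega|/M$.

A point $(o_1,o_2)$ of $\Omega\times\Omega$ fails to separate the pair only if $o_1,o_2\in E_t$ for some $t$. Suppose that $|o_1\la a\ra|\geq|o_2\la a\ra|$.
Both numbers are powers of $p$, so $o_1$ determines $t$ modulo $|o_2\la a\ra|$. This leaves at most $|\Omega|/M$ choices for $o_2$. By symmetry, the
proportion of failures is at most $2/M$ for each pair, and at most $1/n$ in total.

(i) By Theorem~\ref{embed}, there is a $p$-set $\Omega_0$ on which the elements $a$ of the pairs have no fixed point. Let $d_0$ be its period, and put
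$m:=2n+1$ and $M:=md_0$. By the same theorem, there is a $p$-set $\Omega_1$, of period $d_1$, on which the following elements have no fixed point, for every pair $(g,a)$:
$$a^i\ \ (0<i\leq M),\qquad a^ig^{-1}\ \ (|i|\leq M),\qquad[a^{jd_0},g']\ \ (0<j<m,\ 1\neq g'\in G(a,a)).$$

For $o\in\Omega_0$, the integral cycle $[a^{d_0}]_o$ is non-zero. Indeed, the component of $o$ is a tower of normal coverings of degree $p$ of the bouquet.
Consider the last floor on which $a$ fixes the image of $o$. It is not the top floor. There, the lift of $a$ is a loop which does not lift to a loop on the next floor,
so it is non-zero in homology. The cycle $[a^{d_0}]_o$ projects to $d_0$ times this loop.

There are at most $n|\Omega_0|$ such cycles. Choosing its values one edge at a time, we find a cochain $f$ with values in $\{0,\dots,n|\Omega_0|\}$ which vanishes on
none of them. Its values on them are at most $B:=n^2|\Omega_0|^2$ in absolute value. Let $p^r$ be the least power of $p$ with $p^r\geq Bd_1$, and let $\Omega_2$ be the
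covering of $\Omega_0$ defined by $f\bmod p^r$. On each fibre of $\Omega_2\to\Omega_0$, the element $a^{d_0}$ acts as a translation of order at least $d_1$. Therefore:
\begin{itemize}
\item every $\la a\ra$-orbit in $\Omega_2$ has cardinality divisible by $d_1$;
\item for $o_2\in\Omega_2$ and $d_0\mid k$, there is a deck transformation of $\Omega_2\to\Omega_0$ taking $o_2$ to $o_2a^k$.
\end{itemize}

Put $\Omega:=\Omega_1\times\Omega_2$. Let $1\neq g'\in G(a,a)$ and $k=jd_0$, with $0<j<m$. We claim that no $o=(o_1,o_2)\in\Omega$ satisfies both
$og'=oa^t$ and $oa^kg'=oa^{k+t'}$, for some $t,t'$. Otherwise, applying the deck transformation to the first equation, we get $o_2a^kg'=o_2a^{k+t}$. Hence
$t\equiv t'\bmod d_1$. Then $o_1a^kg'=o_1a^{t+k}=o_1g'a^k$, against the choice of $\Omega_1$.

Now fix $o\in\Omega$ and a pair $(g,a)$. We have $d=|o\la a\ra|>M$. By the claim, each $g'$ prevents at most one of the $m$ indices $0,d_0,\dots,(m-1)d_0$ from being
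exposed. For at most $n$ of these indices, $e_i$ lies on the lift of $g$ at $o$. So one of them is exposed and has $e_i$ off this lift. The same holds for the indices
$-d_0,\dots,-md_0$. Suppose that $oa^s=og$ and $[a^s]_o\equiv[g]_o\bmod p$. Then Lemma~\ref{window} gives $oa^{s_0}=og$ with $|s_0|<M$, against the choice of $\Omega_1$.

It follows that the covering of $\Omega$ given by Lemma~\ref{abelian}, for the triples $(a,g^{-1},1)$, separates all pairs at all points. For fixed $p$, each $p$-set
in the construction has cardinality polynomial in $n$ and in the cardinalities of the previous ones.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{double}]
Put $M:=2n+1$. For each triple $(a,h,b)$, consider the pairs $(a^ig,c)$ with
$$c\in\{a,b\},\qquad g\in G(a,c),\qquad|i|\leq M,\qquad a^ig\notin\la c\ra,$$
and the pairs obtained by exchanging the roles of $a$ and $b$. Their number and their lengths are $n^{O(1)}$. Take the $p$-set given for them by part (i), respectively (ii),
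of Lemma~\ref{cyclic}. Let $\Omega$ be its product with a $p$-set of height $O(\log n)$ on which the non-trivial elements among $a^i$, $b^j$ and $a^ihb^j$, for $|i|,|j|\leq M$,
have no fixed point. Let $\Omega_f$ be given by Lemma~\ref{abelian}. It satisfies the required bound on the size. So it is enough to show that, if $o\in\Omega$ separates all the pairs,
then every point $(o,v)$ of $\Omega_f$ resolves all the triples.

Suppose that $a^shb^t$ fixes $(o,v)$. Then its lift at $o$ is closed and has zero chain modulo $p$. We have $d=|o\la a\ra|>M$, and all indices with $|i|\leq M$ are exposed. The part of the
lift corresponding to $b^t$ is made of lifts of $b^{\pm1}$ between points of $o\la b\ra$. By \eqref{traverse} and the choice of $o$, for $|i|\leq M$ it can traverse $e_i$ only if
$a^ig\in\la b\ra$ for some $g\in G(a,b)$. Since $\la a\ra\cap\la b\ra=\{1\}$, this happens for at most $n$ values of $i$. The part corresponding to $h$ traverses at most $n$ edges.
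So each of the intervals $[0,M)$ and $[-M,0)$ contains an index $i$ for which $e_i$ lies on neither part. By Lemma~\ref{window}, $s\equiv s_0\bmod pd$, with $|s_0|<M$.

The same argument, applied to the inverse path, gives $ob^{-t}=ob^{-t_0}$ with $|t_0|<M$. Thus $a^{s_0}hb^{t_0}$ fixes $o$, and so it is trivial. By admissibility, $h=1$ and $s_0=0$.
Then $pd\mid s$, and $a^s$ fixes $(o,v)$ because $f$ takes values in a group of exponent $p$.
\end{proof}

\section{From free groups to surfaces}\label{surfaces}
Besides Theorem~\ref{twist} of the appendix, we need a result of Lazarus, Pocchiola, Vegter and Verroust \cite{LPVV}. For any graph embedded in a closed oriented surface of genus $g$,
there are $2g$ loops in general position with respect to the graph which cut the surface into the standard $4g$-gon, and each of which crosses each edge of the graph at most four times.

\begin{proof}[Proof of Theorem~\ref{main}]
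We may discard the curves which pass through no double point, and assume that some curve is left. Let $v\leq N$ be the number of double points.

Let us first reduce to the case where $S$ is closed of genus $g\leq2N+1$. Suppose that $\Gamma$ lies in a compact subsurface with $\pi_1$-injective components. The universal coverings of
these components embed in that of the ambient surface, and their fundamental groups are closed under taking roots. So tautness can be tested in the subsurface. We may therefore replace a small
neighbourhood of each puncture by a one-holed torus. Next, let $Y$ be the union of a regular neighbourhood of $\Gamma$ with those complementary components which are discs. Then $-v\leq\chi(Y)<0$,
and $Y$ has at most $3v$ boundary circles. Collapse handles in the components of the complement of $Y$ until each has genus at most one. We obtain a closed surface $S^+$ with $-4v\leq\chi(S^+)<0$,
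on which $\Gamma$ is taut, and a map $S\to S^+$ which is the identity near $\Gamma$. A $p$-set of $\pi_1(S^+)$ pulls back to a covering of $S$, possibly disconnected, with the same solitary points. It is enough
to find such a covering, satisfying the bounds in (i) or (ii). For (i) we then take any component, and for (ii) a component which minimizes the ratio of the number of non-solitary points to the degree.

So let $S$ be closed of genus $g\leq2N+1$. Apply the result of \cite{LPVV} to $\Gamma$. The loops give standard generators of $\Pi$. Join the base point to each double point $x$ by a path inside
the $4g$-gon. We use these paths to identify $\pi_1(S,x)$ with $\Pi$, and the fibres of a covering with one another.

Let $\xi,\xi'$ be the two branches of $\Gamma$ at $x$. Let $a,b\in\Pi$ be the loops which run once around the corresponding curves, starting along $\xi$ and $\xi'$. Consider any double point with its branches
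ordered as $(\eta,\eta')$, where $\eta$ is on the same curve as $\xi$, and $\eta'$ on the same curve as $\xi'$. Let $u$ and $u'$ be the arcs of these curves from $\xi$ to $\eta$ and from $\xi'$ to $\eta'$,
each shorter than a full turn, and put $h:=u\,u'^{-1}$. If $(\eta,\eta')=(\xi,\xi')$, then $h=1$.

Let $o$ be a point above $x$ in any covering. The two elevations through $o$ cross above $(\eta,\eta')$ exactly at the points of the form $oa^su=ob^{-t}u'$, and this equation reads $oa^shb^t=o$. In the universal
covering, tautness says that $a^shb^t=1$ only if $(\eta,\eta')=(\xi,\xi')$ and $s=t=0$. So the triples $(a,h,b)$ are admissible, and $h\neq1$ for $(\eta,\eta')\neq(\xi,\xi')$. The lift of a curve preserved by $a$
crosses exactly once those preserved by $b$ and by $hbh^{-1}$. Hence the axis of $a$ crosses the axes of these two elements.

If $o$ resolves all the triples attached to $x$, then it is solitary. Indeed, the equations above show that the two elevations have no other crossing. They are also distinct, since otherwise $o$ would give a crossing above
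$(\eta,\eta')=(\xi',\xi)$.

There are at most $2N^2$ triples. Their entries run along at most $4N$ edges of the graph $\Gamma$. So they cross the $2g$ loops $O(gN)$ times, and have length $O(g^2N)=O(N^3)$ in the standard generators.
Theorem~\ref{twist} gives a homomorphism $\phi\colon\Pi\to F$ which sends them to admissible triples, with entries of length $N^{O(1)}$, and kills no $h\neq1$. Apply Theorem~\ref{double} to these images, with
$N^2\leq n\leq N^{O(1)}$, and pull back the resulting $p$-set $\Omega$ by $\phi$. In case (i), all double points are solitary. In case (ii), at most $N|\Omega|/n\leq|\Omega|/N$ of them are not.
\end{proof}

\section{Lower bounds and the lower central series}\label{applications}

\begin{proof}[Proof of Proposition~\ref{sharp}]
Let $\beta$ be the simple curve which cuts $S$ into two one-holed tori, so that $\Pi=F_1\ast_{\la\beta\ra}F_2$. For $u_i\in F_i\smallsetminus\la\beta\ra$, the curve $\alpha=u_1u_2$ is non-power and
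$|\alpha\cap\beta|_G=2$. Suppose that $u_1$ and $u_2$ act trivially on the fibre of a covering $S_K$. Then every elevation of $\alpha$ is homologous to the sum of a lift of $u_1$ and a lift of $u_2$. These can
be made disjoint from the preimage of $\beta$, so $I_K(\alpha,\beta)=0$.

(i) Starting from the standard basis of $F_i$, iterate the substitution $(x,y)\mapsto([x,y],[x,y^{-1}])$, as in \cite{MP1}. After $k$ steps, we get a non-trivial element $u_i$ of length at most $4^k$ in the $k$-th derived
subgroup of $F_i$. As $k\geq2$, it is not a power of $\beta$. A word of length $l$ in the standard generators can be drawn with at most $\binom l2$ double points, so $N(\alpha,\beta)\leq4\cdot16^k$. The $k$-th derived subgroup
of $\Pi$ is contained in $\Pi_{[k]}$, which acts trivially on the fibre of every $p$-covering of height at most $k$. It is also contained in the $2^k$-th term of the lower central series, which dies in every $p$-group of
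order at most $p^{2^k}$.

(ii) Take for $u_i$ the $p^k$-th power of a standard generator of $F_i$. It acts trivially on the fibre of every $p$-covering of degree at most $p^k$. The curve $\alpha$ is made of two spirals, each with $p^k-1$ double
points, which can be joined with at most one further crossing. So $N(\alpha,\beta)\leq4p^k+2$.
\end{proof}

Malestein and Putman \cite{MP1} studied the least number of double points of a non-trivial curve in the $k$-th term of the lower central series of $\Pi$. Their bounds which hold for all surfaces are $\log_8k-1$ from below and
$8k^4$ from above. Theorem~\ref{main} replaces the logarithm by a power of $k$.

\begin{corollary}
Let $\gamma$ be a non-power closed curve whose minimal number of double points is $s\geq1$. If $\gamma$ represents an element of the $k$-th term of the lower central series of $\Pi$, then $k<2(s+1)^{C_2}$, where $C_2$ is
the constant of Theorem~\ref{main} for $p=2$.
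\end{corollary}

\begin{proof}
In some $2$-covering of degree $d\leq(s+1)^{C_2}$, two elevations of $\gamma$ meet exactly once. They are then non-zero in homology modulo $2$, so one of them does not lift to a closed curve in some further double covering.
Thus $\gamma$ acts non-trivially on a $2$-set with $2d$ points. A $2$-group of permutations of $2d$ points embeds in the group of unitriangular $2d\times2d$ matrices over $\F_2$, whose nilpotency class is $2d-1$. Hence $k<2d$.
\end{proof}

\appendix

\section{Appendix on free quotients of surface groups}
Baumslag \cite{Baumslag} showed that a surface group is residually free by twisting along the fold of a doubled surface. We need to know that a polynomial amount of twisting also preserves roots and double cosets.

\begin{theorem}\label{twist}
Let $S$ be a closed hyperbolic surface of genus $g$, let $\Pi$ be endowed with standard generators, and let $n\geq4g$. There is a homomorphism $\phi$ from $\Pi$ to a free group $F$ of finite rank, which sends the generators to
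words of length $n^{O(1)}$ and has the following property. Let $(a,h,b)$ be an admissible triple with entries of length at most $n$, such that the axis of $a$ crosses the axes of $b$ and of $hbh^{-1}$. Then
$(\phi(a),\phi(h),\phi(b))$ is admissible, and $\phi(h)=1$ only if $h=1$.
\end{theorem}

\begin{proof}
Write the defining relation as $\prod_{i=1}^g[\alpha_i,\beta_i]=1$ and put $\nu:=\lfloor g/2\rfloor$. For $g$ even, let $F$ be free on the $\alpha_i,\beta_i$ with $i\leq\nu$, and put $y:=\prod_{i\leq\nu}[\alpha_i,\beta_i]$ and
$\mathcal B:=\{y\}$. For $g$ odd, add the generator $x:=\alpha_{\nu+1}$, and put $y:=\prod_{i\leq\nu}[\alpha_i,\beta_i]\cdot x$ and $\mathcal B:=\{x,y\}$. Then $S$ is the double of a compact surface with fundamental group $F$ and
boundary words $\mathcal B$. Accordingly, $\Pi$ embeds in $\la F,\,t_c\ (c\in\mathcal B)\mid t_cc=ct_c\ra$, by the identity on $F$ and
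$$\beta_{g+1-i}\mapsto t_y\alpha_it_y^{-1},\qquad\alpha_{g+1-i}\mapsto t_y\beta_it_y^{-1}\qquad(i\leq\nu),$$
together with $\beta_{\nu+1}\mapsto t_yt_x^{-1}$ for $g$ odd. Its image consists of the words
\begin{equation}\label{form}
w=v_0\,t_{c_1}\,v_1\,t_{c_2}^{-1}\,v_2\cdots t_{c_k}^{-1}\,v_k\qquad(k\text{ even},\ v_i\in F),
\end{equation}
with alternating exponents. Let $\|w\|$ be the least value of $k+\sum|v_i|$. It is subadditive, and it is attained by a \emph{reduced} word, that is, one with $v_i\notin\la c_i\ra$ whenever $c_i=c_{i+1}$. The standard generators
have $\|\cdot\|\leq3$. Replacing $n$ by $3n$, we may assume that $\|a\|,\|h\|,\|b\|\leq n$. Note that $n\geq8$ and $|c|\leq n$ for $c\in\mathcal B$.

Put $m:=50n^3$, and let $\phi$ be the identity on $F$ and send $t_c$ to $c^m$. Call an element of $\Pi$ \emph{elliptic} if it is conjugate into the fundamental group of one of the two halves of $S$. Each conjugate of such a
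group is mapped isomorphically onto $F$ by $\phi$.

We write $\tl(A)$ for the translation length of $A\in F$ on the Cayley tree $T$. The axes of two non-commuting elements $A,B$ share fewer than $\tl(A)+\tl(B)$ edges. Let us call \emph{boundary lines} the axes of the conjugates of
the elements of $\mathcal B$, oriented by these conjugates. Two distinct boundary lines share fewer than $2n$ edges.

\smallskip\noindent\emph{Step 1: if $w\neq1$ and $\|w\|\leq21n^3$, then $\phi(w)\neq1$.}
Let \eqref{form} be reduced, with all $|v_i|\leq R$, and put $D:=R+2n$. The image of this word traces a path in $T$. It consists of short segments $v_i$, alternating with long segments of length at least $m$ on boundary lines
$L_1,\dots,L_k$, where $L_i\neq L_{i+1}$. Suppose that $m>2D$, and let $\sigma_i$ be the $i$-th long segment with $D$ edges removed at each end. Of the $D$ edges following $\sigma_i$, at most $R$ lie in the next short segment and
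fewer than $2n$ lie in $L_{i+1}$. So the geodesic from the end of $\sigma_i$ to the start of $\sigma_{i+1}$ begins with the first of these edges. A symmetric statement holds at its other end. Hence the straightened path contains
all the $\sigma_i$, in order, separated by gaps of length at most $3D$. For $R=21n^3$, this proves the claim if $k>0$. The case $k=0$ is clear.

\smallskip\noindent\emph{Step 2: if $w$ is a non-power with $\|w\|\leq n$, then $\phi(w)$ is a non-power; if $w$ is not elliptic, then also $\tl(\phi(w))\geq m/2$.}
The elliptic case is clear. Otherwise, conjugate $w$ by an initial part of \eqref{form}, so that the base vertex of the Bass--Serre tree lies on its axis. Now $\|w\|\leq3n$, $k>0$, and the bi-infinite repetition of \eqref{form} is reduced.
Apply Step~1 to it, with $R=3n$ and $D=5n$. The straightened path is the axis $\ell$ of $\phi(w)$. It contains segments $\sigma_i\subset L_i$, for $i\in\Z$, of length at least $m-2D\geq m/2$. This gives the bound on $\tl(\phi(w))$.

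The segment $L_i\cap\ell$ extends $\sigma_i$ by at most $3D+2n\leq4D$ on each side. Any other boundary line meets $\ell$ in length at most $3D+4n\leq4D$. Suppose that $\phi(w)=z^r$, with $r\geq1$. Then $z$ translates along $\ell$ and permutes
the boundary lines. So $zL_i=L_{i+j}$ for all $i$, where $rj=k$. Since $\ell$ runs alternately with and against the orientations of the $L_i$, the integer $j$ is even. Hence the initial part $w_j$ of \eqref{form} which ends with the $j$-th letter $t_c^{\pm1}$ lies in $\Pi$.

The long segments numbered $0$ and $j$ end at $v_k^{-1}$ and $\phi(w_j)$. These vertices are within $5D$ of the terminal points of $L_0\cap\ell$ and $L_j\cap\ell$, and $z$ takes the first of these points to the second. So $zv_k^{-1}=\phi(w_j)v$, for some $v\in F$ with
$|v|\leq10D$. Thus $z=\phi(\zeta)$, where $\zeta=w_jvv_k\in\Pi$ and $\|\zeta\|\leq53n$. Now $\zeta^rw^{-1}\in\ker\phi$ and $\|\zeta^rw^{-1}\|\leq162n^2\leq21n^3$. By Step~1, $w=\zeta^r$, so $r=1$.

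\smallskip\noindent\emph{Step 3: double cosets.}
By Steps~1 and 2, $A:=\phi(a)$ and $B:=\phi(b)$ are non-powers which do not commute. It remains to show that $H:=\phi(h)=A^sB^t$ implies $h\in\la a\ra\la b\ra$.

Suppose first that $a$ is not elliptic. The segment $[1,A^{-s}]$ contains $|s|\tl(A)$ edges of the axis of $A$. It lies in the union of $[1,B^t]$ with a segment of length $|H|$, and all but at most $|B|$ edges of $[1,B^t]$ lie on the axis of $B$. Therefore
$$|s|\,m/2\leq|s|\tl(A)\leq|H|+|B|+\tl(A)+\tl(B)\leq4n^2m.$$
So $|s|\leq8n^2$, and the element $[a^{-s}h,b]$ of $\ker\phi$ has $\|\cdot\|\leq21n^3$. By Step~1, $a^{-s}h$ commutes with $b$, and hence lies in $\la b\ra$. The case where $b$ is not elliptic is symmetric.

Finally, suppose that $a$ and $b$ are both elliptic. Take the curves along which $S$ is doubled to be geodesics. The axes of $a$, $b$ and $hbh^{-1}$ cross none of their lifts. Since the first axis crosses the other two, all three lie in the
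interior of the same complementary region. So $a$, $b$ and $h$ belong to the stabilizer of this region, on which $\phi$ is injective. Then $h=a^sb^t$.
\end{proof}

\end{document}
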